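\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\AV}{AV}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sol}{Sol}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}

\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}

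\title{Symmetry Breaking Operators\\ and the Orbit Method in the Stable Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H\subset G$ be linear real reductive groups and let $V$ be any irreducible Harish-Chandra module for $G$. The imaginary part of the infinitesimal character of $V$ and a nilpotent cycle of a Levi subgroup determine a cycle $\Lambda$ in $\fg^*$. Assume that the points of $\Lambda\cap\fh^\perp$ have trivial stabilizers in $H$. We prove that the dimension of the space of $H$-invariant functionals on $V$ is the number of points of the reduction of $\Lambda$, counted with multiplicities, and that the higher extension groups vanish. When this number is finite, all the functionals are continuous. For irreducible representations of $\GL(n,\R)$ or $\GL(n,\C)$ in general position, it follows that the number of symmetry breaking operators for a tensor product is governed by the additive Deligne--Simpson problem, hence by a Kac--Moody root system. The proof uses reduction modulo primes at which Frobenius acts as complex conjugation.
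\end{abstract}

\section{Introduction}

The first question in T.~Kobayashi's program on \emph{symmetry breaking operators} \cite{ko} is to count them. Answers are known for principal series of particular pairs (see \cite{fr,ksp}). For tensor products of representations of the conformal group, such operators were constructed in \cite{co} in the scalar case and by Clerc and Koufany \cite{ck} in the spinorial case. For general pairs there are criteria for finiteness or boundedness of the multiplicities \cite{ag,ki1,koo}, and for spherical subgroups there is a necessary condition for existence \cite{gs}. The orbit method predicts more: the multiplicity should be read off from the intersection of a coadjoint orbit with $\fh^\perp$. Formulas of this kind are known for admissible restrictions of discrete series \cite{pa} and for $K$-types of tempered representations \cite{hsw}. For Gross--Prasad pairs, Nelson and Venkatesh \cite{nv} obtained an asymptotic version at \emph{stable} points.

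The present paper proves an exact formula under a stability assumption (Theorem~\ref{main}). It applies to any reductive pair, spherical or not, and to any irreducible representation, unitary or not. It reads
\begin{gather*}
\dim\Hom_{\fh,K\cap H}(V,\C)=\sum_{\xi\in(\Lambda\cap\fh^\perp)/(K\cap H)}\mu(\xi),
\end{gather*}
where $(\Lambda,\mu)$ is the cycle defined in Section~\ref{S22}. No condition is imposed on the real part of the infinitesimal character, and no parameter has to be large. We know of no earlier exact formula in this generality.

The method is reduction modulo $p$. In characteristic $p$ a module has a \emph{$p$-support}, an invariant studied for holonomic modules by Kontsevich and Bitoun \cite{bi,kon}. For well-chosen primes we show that it is the cycle $\Lambda$ (Section~\ref{S33}). The multiplicity can then be computed point by point, using Premet's theorem on support varieties \cite{pr}, in the spirit of the Hamiltonian reduction of \cite{bfg}. A finiteness argument carries the result back to characteristic $0$ (Section~\ref{S42}).

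For tensor products of irreducible representations of $\GL(n,\R)$ or $\GL(n,\C)$ in general position, the answer is explicit (Theorem~\ref{gln}). It is an archimedean counterpart of the results of Hausel, Letellier and Rodriguez-Villegas over finite fields \cite{hlr}.

Two limitations should be stated. When the multiplicity is infinite, the result concerns Harish-Chandra modules only. Stabilizers of positive dimension are not treated, and they do occur for the conformal groups of $\R^n$, $n\geq3$.

\section{Harish-Chandra modules and their cycles}

This section introduces the geometric objects which enter the formula. The representation theory used here is classical, and \cite{hs,vo1,vo2} serve as references.

\subsection{The groups and the multiplicities}

Let $H\subset G$ be connected reductive algebraic groups defined over $\R$, identified with their complex points. Let $G_\R$ be an open subgroup of $G(\R)$ and $H_\R$ an open subgroup of $H(\R)\cap G_\R$. Realize them as groups of real matrices stable under transposition. Let $K_\R$, $K'_\R$ be their subgroups of orthogonal matrices and $K$, $K'$ the complexifications. The Cartan decompositions of the complex Lie algebras are written
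\begin{gather*}
\fg=\fk\oplus\fs,\qquad \fh=\fk'\oplus\fs'.
\end{gather*}
Identify $\fg$ with $\fg^*$ by the trace form, and set
\begin{gather*}
E=\fs\cap\fh^\perp,\qquad d=\dim\fs'.
\end{gather*}

Let $V$ be an irreducible $(\fg,K)$-module and $V^\infty$ its Casselman--Wallach globalization. Define, in $\mathbb N\cup\{\infty\}$,
\begin{gather*}
m(V)=\dim\Hom_{\fh,K'}(V,\C),\qquad m^\infty(V)=\dim\Hom_{H_\R}(V^\infty,\C),
\end{gather*}
the second space consisting of continuous functionals. By density, $m^\infty(V)\leq m(V)$.

Let $\varepsilon=\bigwedge^d\fs'$. It is a character of the component group of $K'$, on which $\fh$ acts trivially. Consider the relative cochain complex
\begin{gather}\label{complex}
C^j=\Hom_{K'}\big(\textstyle\bigwedge^j\fs',V\otimes\varepsilon\big).
\end{gather}
By Poincar\'e duality, $\Ext^j_{\fh,K'}(V,\C)$ is the dual of $H^{d-j}(C)$. In particular $m(V)=\dim H^d(C)$.

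\subsection{The cycle of an irreducible representation}\label{S22}

Real and imaginary parts of weights refer to the real span of the characters of a maximal torus of $G$. Let $W$ be the Weyl group. By the reduction to real infinitesimal character \cite{sv,vo2},
\begin{gather*}
V\simeq\Ind_{L_\R U_\R}^{G_\R}\big(\tau\otimes e^{i\nu}\big)\qquad\text{(normalized induction)}.
\end{gather*}
Here $\nu\in\fs_\R$, the group $L$ is the centralizer of $\nu$, $LU$ is a real parabolic subgroup, and $\tau$ is an irreducible Harish-Chandra module for $L_\R$ with real infinitesimal character $\lambda_0$. The pair $(\nu,\tau)$ is unique up to conjugation by $K_\R$. The infinitesimal character of $V$ is $\lambda=\lambda_0+i\nu$.

Let $K_L=K\cap L$ and let $\mathcal N$ be the nilpotent cone of $\fl\cap\fs$. It is a finite union of conic $K_L$-orbits. The associated cycle of $\tau$ is a sum $\sum m_O[\overline O]$, with $m_O>0$, over certain $K_L$-orbits $O\subset\mathcal N$ of the same dimension \cite{vo1}. Its support is $\AV(\tau)$. Set
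\begin{gather*}
\Lambda=K\cdot\big(\nu+\AV(\tau)\big),\qquad \mu(\xi)=m_O\quad\text{for}\quad\xi\in K\cdot(\nu+O).
\end{gather*}
An element of $\fs$ which is $G$-conjugate to $\nu$ is $K$-conjugate to $\nu$. Hence, denoting by $\xi_s$ the semisimple part of $\xi$,
\begin{gather}\label{fibre}
\{\xi\in\fs,\ \xi_s\in G\cdot\nu\}=K\cdot(\nu+\mathcal N)\simeq K\times_{K_L}(\nu+\mathcal N).
\end{gather}
So $\Lambda$ is closed in $\fs$ and has pure dimension
\begin{gather*}
\delta=\dim\fu+\dim\AV(\tau),
\end{gather*}
which is the Gelfand--Kirillov dimension of $V$.

The module $\tau$ can be recovered from the Jacquet module. Let $H_j(\fu,V)_\nu$ be the direct summand of $H_j(\fu,V)$ on which the infinitesimal characters of $\fl$ have imaginary part $\nu$.

\begin{prop}\label{jacquet}
We have $H_0(\fu,V)_\nu\simeq\tau\otimes e^{i\nu+\rho_\fu}$.
\end{prop}

\begin{proof}
By the Casselman--Osborne lemma, the infinitesimal characters in $H_j(\fu,V)$ have the form $w\lambda+\rho_\fu$ with $w\in W$. If $w\nu$ and $\nu$ agree on the split centre of $\fl$, a comparison of norms gives $w\nu=\nu$, so that $w$ is in the Weyl group of $L$. Thus at most one weight of the split centre has imaginary part $\nu$.

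By \cite[Proposition 2.32]{hs}, a weight which occurs in $H_j$ with $j>0$ exceeds a weight of $H_0$ by a non-empty sum of roots. Hence $H_j(\fu,V)_\nu=0$ for $j>0$. By \cite[Theorem 3.6]{hs}, the numerator of the character of $H_0(\fu,V)_\nu\otimes e^{-\rho_\fu}$ is then the part of the numerator of the character of $V$ whose exponents have imaginary part $\nu$. In the formula for an induced character, the term conjugated by $g$ has exponents with imaginary part $\Ad(g)\nu$. So this part is the numerator of the character of $\tau\otimes e^{i\nu}$, and the result follows from the irreducibility of $\tau$.
\end{proof}

\subsection{Stability and transversality}

Let $\fg_\xi$ be the centralizer of $\xi$, and set
\begin{gather*}
Y=\Lambda\cap\fh^\perp=\Lambda\cap E.
\end{gather*}
We call $V$ \emph{stable} for $H$ if $\fh\cap\fg_\xi=0$ for every $\xi\in Y$. This includes the case where $Y$ is empty. The following sufficient condition involves $\nu$ only.

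\begin{prop}
Choose a maximal torus of $G$ containing a maximal torus $T'$ of $H$, and conjugate $\nu$ into its Lie algebra. If $\langle w\nu,\gamma\rangle\neq0$ for all $w\in W$ and all non-trivial cocharacters $\gamma$ of $T'$, then $V$ is stable.
\end{prop}

\begin{proof}
Let $\xi\in Y$ have an infinite stabilizer in $H$. The closed orbit in $\overline{H\cdot\xi}$ has an infinite reductive stabilizer, so it contains a point $\xi'$ fixed by some $\gamma\neq0$. Both $\xi'$ and its nilpotent part are orthogonal to $\gamma$. Hence so is $\xi'_s$, which is conjugate to $\nu$ and commutes with $\gamma$.
\end{proof}

By the \emph{generic lengths} of a coherent sheaf we mean its lengths at the generic points of its support. The next lemma is also valid in characteristic $p$, for the action of $K$ on the Frobenius twist of $\fs$.

\begin{lem}\label{transv}
Let $E'\subset\fs$ be a subspace, and let $\xi\in E'$ satisfy $[\fk,\xi]+E'=\fs$. Let $\mathcal F$ be a $K$-equivariant coherent sheaf on $\fs$. Near $\xi$ we have $\Tor_j(\mathcal F,\mathcal O_{E'})=0$ for $j>0$, and restriction to $E'$ preserves the codimension of the support and the generic lengths.
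\end{lem}

\begin{proof}
The action map $a\colon K\times E'\to\fs$ is smooth near $K\times\{\xi\}$. In the twisted case it is a smooth map preceded by the Frobenius morphism of $K$. In both cases $a$ is flat there, and the inverse image of a reduced $K$-stable subvariety is the product of $K$ with a reduced variety. Now equivariance identifies the derived inverse image of $\mathcal F$ with $\mathcal O_K\boxtimes(\mathcal F\otimes^L\mathcal O_{E'})$.
\end{proof}

\begin{prop}\label{dimY}
Assume that $V$ is stable. Then $[\fk,\xi]+E=\fs$ for every $\xi\in Y$. If $Y\neq\varnothing$, the open $K$-orbits of $\Lambda$ meet $Y$ in a dense subset, and $Y/K'$ is an affine variety of pure dimension $\delta-\dim H$.
\end{prop}

\begin{proof}
An element $x\in\fs$ orthogonal to $[\fk,\xi]+E$ lies in $\fs'$, and $[\xi,x]\in\fk$ is orthogonal to $\fk$. Thus $x\in\fh\cap\fg_\xi=0$. By Lemma~\ref{transv}, $Y$ has pure dimension $\delta-d$, and the smaller orbits meet it in smaller dimension. The stabilizers in $K'$ are finite, so all $K'$-orbits in $Y$ are closed and have dimension $\dim K'=\dim H-d$.
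\end{proof}

\section{Reduction modulo $p$}

In this section we choose a prime $p$ and identify $\Lambda$ with the support of the reduction of $V$.

\subsection{Models and the choice of the prime}

The groups, the varieties and the finitely generated modules under consideration have models over a finitely generated subring $R\subset\C$. We enlarge $R$ finitely many times without further notice. In particular, finitely many non-zero elements may be inverted.

A module is equipped with a good filtration, stable under the relevant group. By generic freeness we may assume that the graded pieces are free over $R$. We may also assume that finitely many given geometric facts remain true in all geometric fibres over $R$. This applies to \eqref{fibre}, to the orbits in $\mathcal N$, to the cycle of $\gr\tau$, to stability, and to the structure of $Y\to Y/K'$. We assume that $R$ contains the coordinates of $\lambda_0$ and $\nu$, and that the distinct $W$-conjugates of $\nu$ remain distinct in all fibres. Finally we arrange that $R=R_0[i]$, with $R_0\subset\R$ finitely generated.

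\begin{lem}\label{prime}
There are arbitrarily large primes $p$ and homomorphisms $R\to\kk=\overline{\mathbb F}_p$ which map $R_0$ into $\mathbb F_p$ and for which $i^p=-i$.
\end{lem}

\begin{proof}
A system of polynomial equations over $\mathbb Z$ with a real solution has a real algebraic solution. So $R_0$ maps to a real number field. Embed this field in a Galois extension of $\mathbb Q$ containing $i$. By Chebotarev's theorem, infinitely many primes of this extension have complex conjugation as Frobenius element, and almost all of them will do.
\end{proof}

Such a homomorphism is chosen after the last enlargement of $R$. In the rest of this section, groups, Lie algebras and varieties are taken over $\kk$, and $V_\kk$ is the reduction of $V$.

The elements $x^p-x^{[p]}$, $x\in\fg$, generate a central subalgebra $Z_p$ of $U(\fg)$, whose spectrum is the Frobenius twist of $\fg$. The fibre of $U(\fg)$ at $\xi$ is the finite-dimensional algebra
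\begin{gather*}
U_\xi(\fg)=U(\fg)/\big(x^p-x^{[p]}-\xi(x)^p\big).
\end{gather*}
A finitely generated $U(\fg)$-module is a finitely generated $Z_p$-module, and its support over $Z_p$ is its \emph{$p$-support}. We omit Frobenius twists from the notation for subvarieties of $\fg$. The module $V_\kk$ is a $K$-equivariant coherent sheaf on the twist of $\fs$, because the action of $\fk$ is restricted.

\subsection{Invariants of a restricted subalgebra}

Let $\fa$ be a restricted subalgebra of $\fg$ of dimension $r$, and let $u(\fa)$ be its restricted enveloping algebra. Consider the following conditions on $\xi$:
\begin{gather}\label{cond}
\xi\in K\cdot(2i\nu+\mathcal N),\qquad \xi(\fa)=0,\qquad \fa\cap\fg_\xi=0.
\end{gather}

\begin{prop}\label{free}
Assume \eqref{cond}. Every finite-dimensional $U_\xi(\fg)$-module $S$ is projective over $u(\fa)$, and
\begin{gather}\label{dimS}
\dim S^\fa=p^{-r}\dim S.
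\end{gather}
\end{prop}

\begin{proof}
By Premet's theorem \cite{pr}, the support variety of $S$ is contained in $\fg_\xi$. It therefore meets $\fa$ only in $0$, and this implies projectivity \cite{fp}. The same holds with $c\xi$ in place of $\xi$, for $c\neq0$.

Let $t\neq0$ be a left integral of $u(\fa)$. For any $u(\fa)$-module $M$ we have $tM\subset M^\fa$, with equality if $M$ is projective.

We first prove \eqref{dimS} for $U_{c\xi}(\fg)$-modules, for all but finitely many $c$. Following \cite{ps}, let $B_\hbar$ be the algebra generated by $\fg$ with the relations
\begin{gather*}
xy-yx=\hbar[x,y],\qquad x^p-\hbar^{p-1}x^{[p]}=\xi(x)^p.
\end{gather*}
These algebras form a free family over $\kk[\hbar]$, on which $\fa$ acts by restricted derivations. For $\hbar\neq0$ we have $B_\hbar\simeq U_{\xi/\hbar}(\fg)$.

The algebra $B_0$ is commutative and local. As $\fa\cap\fg_\xi=0$, the infinitesimal group with Lie algebra $\fa$ acts freely on its spectrum. Modules over the smash product $B_0\#u(\fa)$ thus correspond to modules over the local ring $B_0^\fa$. So there is a unique simple one, the algebra of functions on the orbit, and it is free of rank one over $u(\fa)$. Consequently the quotient of $B_0\#u(\fa)$ by its radical is a matrix algebra of size $p^r$, in which $t$ is not zero. There are then elements $f_j,b_j\in B_0\#u(\fa)$ such that
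\begin{gather*}
\sum_{j=1}^{p^r}f_j\,t\,b_j
\end{gather*}
is invertible. Lift them to the family. The sum remains invertible for all but finitely many $\hbar$. For these values every $B_\hbar\#u(\fa)$-module satisfies $M=\sum f_jtM$, whence $\dim M\leq p^r\dim M^\fa$.

Apply this to $M=S\otimes F$, where $S$ is a $U_{\xi/\hbar}(\fg)$-module, $F$ is a $u(\fa)$-module and $\fa$ acts diagonally. Sum over the composition factors $F$ of $u(\fa)$, counted with multiplicities. As $S$ is projective,
\begin{gather*}
\dim S=\dim\big(S\otimes u(\fa)\big)^\fa=\sum_F\dim(S\otimes F)^\fa\geq p^{-r}\sum_F\dim S\dim F=\dim S.
\end{gather*}
So equality holds for each $F$, and the trivial module gives \eqref{dimS}.

We now pass to $c=1$ by a deformation. We may assume that $S$ is simple and, after conjugation, that $\xi=2i\nu+e$ with $e\in\mathcal N$. By the Kac--Weisfeiler theorem (see \cite{fp}), $S$ is induced from a $U_\xi(\fl)$-module $S_0$, on which $\fu$ acts by zero. Choose a cocharacter $\gamma$ of $L$ with $\Ad(\gamma(a))e=a^2e$. Twist $S_0$ by $\gamma(a)$, tensor it with the character $s^p\nu$ of $\fl$, and induce. Since $\nu$ is rational over $\mathbb F_p$, the $p$-character of the resulting module $S_{a,s}$ is $(2i+s^p-s)\nu+a^2e$. It equals $a^2\xi$ on the curve
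\begin{gather*}
s^p-s=2i\big(a^2-1\big),\qquad a\neq0.
\end{gather*}
This curve is irreducible, because a polynomial of odd degree is not a square. On it the $S_{a,s}$ form an algebraic family of projective $u(\fa)$-modules, with $S_{1,0}=S$. The dimension of the invariants is upper semicontinuous. It equals the rank of $t$, which is lower semicontinuous. So it is constant, and \eqref{dimS} follows from the case of general $a$.
\end{proof}

\begin{prop}\label{sheaf}
Let $M$ be a finitely generated $U(\fg)$-module on which the action of $\fa$ is restricted. Assume that all points of its $p$-support satisfy \eqref{cond}. Then $H^j(u(\fa),M)=0$ for $j>0$. The $Z_p$-module $M^\fa$ has the same support as $M$, and its generic lengths are those of $M$ divided by $p^r$. For $\fa=\fu$, the last assertion also holds for $M/\fu M$.
\end{prop}

\begin{proof}
Let $\mathfrak m$ be a maximal ideal of $Z_p$. By Proposition~\ref{free}, the modules $M/\mathfrak m^nM$ are projective, hence injective, over $u(\fa)$. The cohomology of $M$ is computed by a complex of finite sums of copies of $M$, so its completion at $\mathfrak m$ is $\varprojlim H^j(u(\fa),M/\mathfrak m^nM)$. This gives the vanishing.

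It follows that $M\mapsto M^\fa$ is exact on the modules under consideration. In particular it commutes with taking fibres over $Z_p$. By \eqref{dimS} it preserves supports and divides the dimensions of the fibres by $p^r$. For generic lengths, filter $M$ by the powers of a minimal prime of its support, and look at general fibres of the quotients.

Projective modules over the local algebra $u(\fu)$ are free, so the same argument applies to $\fu$-coinvariants.
\end{proof}

\subsection{The $p$-support of a Harish-Chandra module}\label{S33}

\begin{prop}\label{psupp}
The $p$-support of $V_\kk$ is $2i\Lambda$. Its generic length along $K\cdot(2i\nu+O)$ is $m_O\,p^\delta$.
\end{prop}

\begin{proof}
Let $\xi$ be in the $p$-support. After conjugation by $G$, it vanishes on the nilradical of a Borel subalgebra. The fibre at $\xi$ then contains a highest weight vector. The action of the Harish-Chandra centre shows that its weight is $\beta=w(\lambda_0+i\nu)-\rho$ for some $w\in W$. Take coordinates in a basis of cocharacters. By Lemma~\ref{prime}, the restriction of $\xi$ to the Cartan subalgebra satisfies
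\begin{gather*}
\xi^p=\beta^p-\beta=-2i\,w\nu=(2i\,w\nu)^p.
\end{gather*}
So $\xi_s$ is conjugate to $2i\nu$, and by \eqref{fibre} the $p$-support lies in $K\cdot(2i\nu+\mathcal N)$.

Let $T=\tau\otimes e^{\rho_\fu}$, which has real infinitesimal character. The same computation for $\fl$ shows that the $p$-support of $T_\kk$ lies in $\mathcal N$. Being $K_L$-stable, it is a cone. For a coherent sheaf with conic support, passing to the associated graded module changes neither the support nor the generic lengths. Now $\gr Z_p$ is the algebra of $p$-th powers, over which $\gr T_\kk$ has generic length $m_Op^{\dim O}$ along $O$. Hence $T_\kk\otimes e^{i\nu}$ has $p$-support $2i\nu+\AV(\tau)$, with generic lengths $m_Op^{\dim O}$.

Since $\fg=\fu+\fl+\fk$, the $\fu$-coinvariants of the model of $V$ form a finitely generated model of $H_0(\fu,V)$, with reduction $V_\kk/\fu V_\kk$. We take its summand given by Proposition~\ref{jacquet} as the model of $T\otimes e^{i\nu}$. On the $p$-supports of the other summands, the semisimple part is $L$-conjugate to some $2i\,w\nu\neq2i\nu$. So the part of $V_\kk/\fu V_\kk$ supported on $2i\nu+\mathcal N$ is $T_\kk\otimes e^{i\nu}$.

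The elements $x^p-x^{[p]}$, $x\in\fu$, cut out the subspace $\fl\cap\fs$ of $\fs$. Let $M$ be the direct summand of the restriction of $V_\kk$ to this subspace which is supported on $2i\nu+\mathcal N$. Then $M/\fu M=T_\kk\otimes e^{i\nu}$. For $\xi\in2i\nu+\mathcal N$, the map $\ad\xi$ is invertible on $\fg/\fl$. Therefore $\fu\cap\fg_\xi=0$ and $[\fk,\xi]+\fl\cap\fs=\fs$. By Proposition~\ref{sheaf}, $M$ has support $2i\nu+\AV(\tau)$ and generic lengths $m_Op^{\dim O+\dim\fu}$. Lemma~\ref{transv} concludes the proof.
\end{proof}

\section{The multiplicity formula}

\subsection{Statement of the main theorem}

\begin{theor}\label{main}
Let $V$ be an irreducible Harish-Chandra module which is stable for $H$.
\begin{enumerate}
\item[$(i)$] $\Ext^j_{\fh,K'}(V,\C)=0$ for all $j>0$.
\item[$(ii)$] If $Y$ is empty, then $m(V)=m^\infty(V)=0$. Otherwise $\delta\geq\dim H$.
\item[$(iii)$] If $\delta=\dim H$, then $Y/K'$ is finite and $m(V)=m^\infty(V)<\infty$. If moreover $K'$ acts freely on $Y$, then
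\begin{gather}\label{formula}
m(V)=m^\infty(V)=\sum_{\xi\in Y/K'}\mu(\xi).
\end{gather}
\item[$(iv)$] If $\delta>\dim H$ and $K'$ has a free orbit in $Y$, then $m(V)=\infty$.
\end{enumerate}
\end{theor}

Stability is automatic when $Y$ is empty. So $(ii)$ shows that $\Lambda\cap\fh^\perp\neq\varnothing$ is a necessary condition for the existence of an invariant functional on an arbitrary irreducible representation.

The proof has three parts. We show that the cohomology of \eqref{complex} is preserved by reduction, we compute it in characteristic $p$, and we prove the continuity of the functionals.

\subsection{A base change property}\label{S42}

Stability is not used in this subsection.

\begin{lem}\label{good}
Let $M$ be a finitely generated graded $K'$-equivariant $S(\fs)$-module. For suitable $R$, the reductions of $M$ at closed points have no higher $K'$-cohomology, and the $K'$-invariants in each degree form a projective $R$-module which commutes with base change.
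\end{lem}

\begin{proof}
After inverting the order of the component group, we may assume that $K'$ is connected. Choose a finite graded resolution of $M$ by modules $S(\fs)\otimes F_j$, with $F_j$ finite-dimensional. For suitable $R$ it remains exact in all fibres.

In large characteristic the finitely many modules $F_j$ and $\bigwedge^j\fs$ have good filtrations in the sense of Donkin. This property is stable under tensor products and under cokernels of injections \cite[Chapter II.4]{ja}. As in \cite{aj}, the Koszul complex shows that $S(\fs)$ has the property, and then so does $M$. A module with this property is acyclic, and the dimension of its invariants depends only on its character. In each degree the invariants are thus the kernel of a map of constant rank between free modules over the domain $R$.
\end{proof}

\begin{prop}\label{basechange}
For suitable $R$, the spaces $H^j(C)$ and $H^j(C_\kk)$ have the same dimension in $\mathbb N\cup\{\infty\}$, where $C_\kk$ is the complex \eqref{complex} formed with $V_\kk$.
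\end{prop}

\begin{proof}
Let $a_1,\dots,a_N\in U(\fg)^H$ have symbols which generate $S(\fg)^H$. We first recall why $\C[E]^{K'}$ is finite over these symbols, a special case of a theorem of Luna. Let $\xi\in E$ be a non-zero vector of minimal Hermitian norm in a closed $K'$-orbit. Then $\xi$ is orthogonal to $[\fk',\xi]$, and also to $[\fs',\xi]\subset\fk$. By the Kempf--Ness theorem $H\cdot\xi$ is closed. So the only common zero of the symbols on $E/\!/K'$ is the origin, which proves the claim.

By Lemma~\ref{good}, the model $C_R$ is a complex of flat $R$-modules with $C_R\otimes\kk=C_\kk$. Filter it by the filtration of $V$, shifted by the cohomological degree. Then $\gr C_R$ consists of the $K'$-invariants in the Koszul complex of $\fs'$ acting on $\gr V_R\otimes\varepsilon$. By Seshadri's theorem \cite{se}, $S(\fs_R)^{K'}$ is a finitely generated $R$-algebra, over which the terms of $\gr C_R$ are finite modules.

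Over $\C$, the cohomology of $\gr C$ is a finite module over $\C[E]^{K'}$, hence over the symbols of the $a_l$. This fact is expressed by finitely many relations. So for suitable $R$, the module $H^j(\gr C_R)$ is finite over a polynomial ring $R[a_1,\dots,a_N]$, acting through the symbols.

The $a_l$ act on $C_R$ by filtered chain maps. Hence $\gr H^j(C_R)$ is a subquotient of $H^j(\gr C_R)$ over this polynomial ring. By generic freeness we may assume that it is free over $R$, and then $H^j(C_R)$ is free. For a bounded complex of flat modules with flat cohomology, cohomology commutes with base change.
\end{proof}

In characteristic $0$, finiteness of these cohomology spaces over $U(\fg)^H$ was obtained by Kitagawa \cite{ki2} by another method.

\subsection{The computation in characteristic $p$}

Everything in this subsection is over $\kk$. Let $K'^{(1)}$ be the quotient of $K'$ by its Frobenius kernel $K'_1$. Let
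\begin{gather*}
M=V_\kk\big/\big(x^p-x^{[p]},\ x\in\fs'\big)V_\kk
\end{gather*}
be the restriction of the sheaf $V_\kk$ to $E$. The action of $\fh$ on $M$ is restricted.

\begin{prop}\label{charp}
Assume that $V$ is stable. There is a $K'^{(1)}$-equivariant coherent sheaf $\mathcal F$, with support $2iY$ and generic lengths $\mu\,p^{\delta-\dim H}$, such that
\begin{gather*}
H^d(C_\kk)=\mathcal F^{K'^{(1)}},\qquad H^j(C_\kk)=0\quad\text{for}\quad j\neq d.
\end{gather*}
\end{prop}

\begin{proof}
The modules $U(\fh)\otimes_{U(\fk')}\bigwedge^j\fs'$ form a resolution of $\kk$ in the category of $(\fh,K')$-modules. By Lemma~\ref{good}, the $K'$-modules $\Hom(\bigwedge^j\fs',V_\kk\otimes\varepsilon)$ are acyclic. Hence
\begin{gather*}
H^j(C_\kk)=\Ext^j_{\fh,K'}(\kk,V_\kk\otimes\varepsilon).
\end{gather*}

Let $U'$ be the quotient of $U(\fh)$ by the elements $x^p-x^{[p]}$, $x\in\fk'$. There is a Hochschild--Serre spectral sequence
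\begin{gather}\label{hsss}
H^a\big(K'^{(1)},\Ext^b_{U'}(\kk,V_\kk\otimes\varepsilon)\big)\Longrightarrow H^{a+b}(C_\kk).
\end{gather}
Indeed, the functor of $\fh$-invariants has an exact left adjoint, so it sends injectives to injective $K'^{(1)}$-modules. Moreover, an injective $(\fh,K')$-module is a summand of some $(\kk[K']\otimes J)^{K'_1}$, with $J$ injective over $U'$. After the faithfully flat extension $\kk[K'^{(1)}]\subset\kk[K']$, this module becomes $\kk[K']\otimes J$, twisted by the adjoint action. So it is acyclic for $\Hom_{U'}(\kk,\cdot)$.

Let $Z'\subset U'$ be the central polynomial algebra generated by the $x^p-x^{[p]}$, $x\in\fs'$. The algebra $U'$ is free over $Z'$, with fibre $u(\fh)$ at the origin. This gives a second spectral sequence
\begin{gather*}
H^a\big(u(\fh),\Ext^b_{Z'}(\kk,V_\kk)\big)\Longrightarrow\Ext^{a+b}_{U'}(\kk,V_\kk).
\end{gather*}
By Propositions~\ref{dimY} and~\ref{psupp} and Lemma~\ref{transv}, the Koszul cohomology $\Ext^b_{Z'}(\kk,V_\kk)$ vanishes for $b\neq d$. For $b=d$ it is $M$, up to a character of $K'^{(1)}$, and $M$ has support $2iY$ and generic lengths $\mu\,p^\delta$. By stability, Proposition~\ref{sheaf} applies to $M$ with $\fa=\fh$. So only the row $b=d$ of \eqref{hsss} is non-zero. Its coefficient module $\mathcal F$ is $M^\fh$ up to a character, and has the stated support and lengths.

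It remains to see that $\mathcal F$ has no higher $K'^{(1)}$-cohomology. By Luna's slice theorem over $\C$, the variety $Y$ has the form $K'\times_\Gamma\Sigma$ locally for the \'etale topology of $Y/K'$, with $\Gamma$ finite and $\Sigma$ affine. We may assume that this persists over $\kk$ and that $p$ does not divide the orders of the groups $\Gamma$. Then equivariant sheaves on $Y$ are acyclic. Filter $\mathcal F$ by the powers of the ideal of $2iY$ to conclude.
\end{proof}

\subsection{Continuity of the functionals}

We return to characteristic $0$. Call a $(\fg,H)$-module \emph{admissible} if it is finitely generated and has finite $H$-multiplicities. The following auxiliary result transfers the formula to smooth vectors. For symmetric subgroups, automatic continuity is due to van den Ban and Delorme \cite{bd}; see also the recent preprint \cite{ac}.

\begin{prop}\label{cont}
Let $N$ be an admissible $(\fg,H)$-module, and let $b\colon N\times V\to\C$ be a pairing invariant under $\fg$ and $K'$. For every $n\in N$, the functional $b(n,\cdot)$ extends continuously to $V^\infty$.
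\end{prop}

Two lemmas are needed. A module with regular infinitesimal character is called \emph{regular holonomic} if its Beilinson--Bernstein localization is so. Harish-Chandra modules are regular holonomic \cite{ka2}. Holonomicity in the first lemma goes back to Petukhov \cite{pe}.

\begin{lem}\label{rh}
An admissible $(\fg,H)$-module with regular infinitesimal character is regular holonomic.
\end{lem}

\begin{proof}
Let $U_\chi$ be the quotient of $U(\fg)$ by this infinitesimal character. It is a Harish-Chandra module for $\fg\times\fg$. Consider the regular functions $\Phi\colon H\to U_\chi$, with the bimodule structure $(x\Phi y)(h)=x\,\Phi(h)\Ad(h)y$. Let $P$ be their quotient by the functions
\begin{gather*}
\tfrac{d}{dt}\Phi\big(e^{tz}h\big)\big|_{t=0}+\Phi(h)z,\qquad z\in\fh.
\end{gather*}
The localization of $P$ is obtained from that of $U_\chi$ by inverse image under the action map of $H$, followed by top de Rham cohomology along $H$. So $P$ is regular holonomic, and in particular has finite length.

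Let $N$ be a simple admissible $U_\chi$-module and $N^\vee$ its $H$-finite dual. Integration over a compact form of $H$ gives a non-zero bimodule map
\begin{gather*}
P\to N\otimes N^\vee,\qquad \Phi\mapsto\int\Phi(h)\,h\,dh.
\end{gather*}
Its target is simple, so it is onto. Hence $N$ is regular holonomic, and there are only finitely many such $N$. Choose an $H$-type in each of them. The length of any admissible $U_\chi$-module is bounded by the total multiplicity of these types, and the lemma follows.
\end{proof}

The \emph{null cone} is the set of $\xi\in\fh^\perp$ such that $0\in\overline{H\cdot\xi}$. Its elements are nilpotent matrices.

\begin{lem}\label{convex}
Let $X\in E\cap\fs_\R$, $Z\in\fs_\R$, $t\in\R$ and $\eta=tX+iZ$. If $\Ad(e^X)\eta$ lies in the null cone, then $\eta=0$.
\end{lem}

\begin{proof}
If $tX=0$, then $\eta$ is both semisimple and nilpotent. Assume that $tX\neq0$. By the Hilbert--Mumford criterion, $\Ad(e^X)\eta$ lies in the sum of the positive eigenspaces of $\ad A$ for some Hermitian matrix $A\in\fh$. Write $A=c_0+\sum c_a\Pi_a$ with $c_a>0$, where $\Pi_a$ is the orthogonal projection on the sum $F_a$ of the eigenspaces for the $a$ largest eigenvalues.

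Let $\Pi_a(s)$ be the orthogonal projection on $e^{-sX}F_a$, and set $\psi_a(s)=\tr(X\Pi_a(s))$. The nilpotent matrix $\eta$ preserves $e^{-X}F_a$, so $\tr\eta=\tr(\eta\Pi_a(1))=0$. Taking real parts gives $\tr X=0$ and $\psi_a(1)=0$.

If $\omega_a$ spans the top exterior power of $F_a$, then
\begin{gather*}
\psi_a(s)=-\tfrac12\tfrac{d}{ds}\log\big\|e^{-sX}\omega_a\big\|^2.
\end{gather*}
The logarithm is convex in $s$, and strictly convex unless $\omega_a$ is an eigenvector of $X$. Hence $\psi_a(0)\geq0$, with equality only if $X$ preserves $F_a$. But $\sum c_a\psi_a(0)=\tr(XA)=0$, as $X\in\fh^\perp$. So $X$ commutes with $A$. Then $\eta$ itself lies in the positive eigenspaces of $\ad A$, and $2tX=\eta+\eta^*$ has no component of weight $0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cont}]
By the translation principle, $V$ is a quotient of $V'\otimes F$, with $F$ a finite-dimensional representation of $G$ and $V'$ irreducible with regular infinitesimal character. Replace $V$ by $V'$, and $N$ by the image of $N\otimes F$ in the dual of $V'$. We may thus assume that $N$ and $V$ have opposite regular infinitesimal characters.

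Let $y\in\fg$ act on $\C[G]\otimes V$ by $\Ad(g^{-1})y$. View $N$ as a right module and set
\begin{gather*}
\mathcal M=N\otimes_{U(\fg)}\big(\C[G]\otimes V\big).
\end{gather*}
This is a $\mathcal D_G$-module, the left-invariant vector fields acting diagonally on $\C[G]\otimes V$. A solution of $\mathcal M$ is a family $f_{n,v}$ which satisfies the differential equations of the matrix coefficients $b(n,gv)$.

By derived localization, $\mathcal M$ is a cohomology module of a direct image along the flag variety. The complex which is integrated is the tensor product of the translates of the localization of $V$ with the derived localization of $N$ at the opposite twist. The latter is regular holonomic, by Lemma~\ref{rh} and the intertwining functors of \cite{bb}. So $\mathcal M$ is regular holonomic.

The generator $n\otimes1\otimes v$ is killed by the annihilator of $v$, acting by left-invariant operators, and by that of $n$, acting by right-invariant operators. Moreover, the $H$-invariants of positive degree act nilpotently on $\gr N$, by admissibility. In the left trivialization, a characteristic covector $(g,\eta)$ of $\mathcal M$ therefore satisfies
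\begin{gather}\label{char}
\eta\in\fs,\qquad \Ad(g)\eta\ \text{lies in the null cone}.
\end{gather}

The pairing $b$ defines a formal solution of $\mathcal M$ at the identity. Formal solutions of a regular holonomic module converge \cite[Chapter VI]{kk}. We continue this solution along the submanifold $\Sigma=\exp(E\cap\fs_\R)$, using Mostow's decomposition
\begin{gather*}
G_\R\simeq(H_\R\times\Sigma\times K_\R)/K'_\R.
\end{gather*}
Let $\varphi(e^X)=\frac12\tr X^2$, a proper function on $\Sigma$. Let $(e^X,\eta)$ satisfy \eqref{char}, and assume that its real part restricts on $\Sigma$ to $t\,d\varphi$ with $t\in\R$. The covectors $\operatorname{Re}\eta$ and $tX$ on $G_\R$ agree along $\Sigma$, and both vanish along the orbit of $H_\R\times K_\R$. So they are equal, and $\eta=0$ by Lemma~\ref{convex}.

The microsupport of the solution complex $\Sol\mathcal M$ is the characteristic variety \cite[Theorem 11.3.3]{ks}. The case $t=0$ shows that $\Sigma$ is non-characteristic. The case $t\neq0$ then shows that $\pm d\varphi$ avoids the microsupport of $(\Sol\mathcal M)|_\Sigma$ outside the identity \cite[Proposition 5.4.13]{ks}. By the microlocal Morse lemma \cite[Corollary 5.4.19]{ks}, the germ at the identity extends uniquely along $\Sigma$.

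The extension is $K'_\R$-invariant, since $b$ is. The module $\mathcal M$ is equivariant under $H\times K$, so a local solution coincides with its small translates. Hence the translates by $H_\R\times K_\R$ glue to an analytic solution $(f_{n,v})$ on $G_\R$.

Extend this solution by zero to $G(\R)$. Let $j$ be the inclusion of $G$ in a smooth projective compactification defined over $\R$. Since $\Sol(j_!\mathcal M)=Rj_*\Sol\mathcal M$, the solution extends to a hyperfunction solution of $j_!\mathcal M$ on the real locus. Hyperfunction solutions of a regular holonomic module are distributions \cite[Section 8]{ka1}. So each $f_{n,v}$ is a tempered distribution on $G_\R$.

It is also $K$-finite and $Z(\fg)$-finite. By a theorem of Harish-Chandra it equals its convolution with some test function, so it has uniform moderate growth. By the Casselman--Wallach theorem \cite{bk}, the $(\fg,K)$-map $v\mapsto f_{n,v}$ extends continuously to $V^\infty$. Evaluation at the identity gives the result.
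\end{proof}

\subsection{The proof of the main theorem}

Assertions $(i)$ and $(ii)$ follow from Propositions~\ref{dimY}, \ref{basechange} and~\ref{charp}, which also give
\begin{gather*}
m(V)=\dim_\kk\mathcal F^{K'^{(1)}}.
\end{gather*}
Filter $\mathcal F$ by the powers of the ideal of $2iY$, and recall that taking invariants is exact on the resulting sheaves.

Assume that $\delta=\dim H$. Then $Y$ is a finite union of closed orbits, all contained in the open orbits of $\Lambda$. On the orbit corresponding to $\xi$, the quotients of the filtration are equivariant vector bundles of total rank $\mu(\xi)$. The invariant sections of such a bundle are the vectors of a fibre fixed by the stabilizer. So $m(V)$ is finite, and it is given by \eqref{formula} when the stabilizers are trivial.

Let $\ell$ be an invariant functional. Then $N=U(\fg)\ell\subset V^*$ is a finitely generated $(\fg,H)$-module. For an irreducible algebraic representation $F$ of $H$,
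\begin{gather*}
\Hom_H(F,N)\subset\Hom_{\fh,K'}(V\otimes F,\C).
\end{gather*}
The module $V\boxtimes F$ for $G\times H$ is stable for the diagonal $H$, with the same $Y$ and the same $\delta$. So the right-hand side is finite-dimensional, and $N$ is admissible. By Proposition~\ref{cont}, $\ell$ is continuous. This proves $(iii)$.

Under the assumptions of $(iv)$, the first quotient of the filtration has full support. Its invariants form a coherent sheaf on the affine variety $Y/K'$ over $\kk$, whose support contains the non-empty open set of free orbits. This set has positive dimension, so the space of sections is infinite-dimensional.\qed

\section{The symmetry breaking operators for tensor products}

\subsection{Restrictions and tensor products}

Let $\pi$ and $\pi'$ be irreducible representations of $G_\R$ and of a reductive subgroup $G'_\R$. The symmetry breaking operators from $\pi$ to $\pi'$ correspond to the functionals on $\pi\boxtimes\pi'^\vee$ which are invariant under the diagonal $G'_\R$. Theorem~\ref{main} thus applies to branching problems. In the same way, the operators from $\pi_1\otimes\pi_2$ to $\pi_3^\vee$ correspond to invariant trilinear forms.

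We allow any number $k$ of factors, and denote the multiplicities by $m(\pi_1,\dots,\pi_k)$ and $m^\infty(\pi_1,\dots,\pi_k)$. Here
\begin{gather*}
Y=\{(\xi_1,\dots,\xi_k),\ \xi_j\in\Lambda(\pi_j),\ \xi_1+\dots+\xi_k=0\}.
\end{gather*}
For a complex group $G_0$ viewed as a real group, $K\simeq G_0$ and $\fs\simeq\fg_0$. Then $\Lambda(\pi)$ is the closure of a single adjoint orbit $C(\pi)$, with a single multiplicity $\mu(\pi)$. The main theorem takes the following form.

\begin{prop}
Let $\pi_1,\dots,\pi_k$ be irreducible representations of a complex semisimple adjoint group $G_0$. If $G_0$ acts freely on $Y$, then
\begin{gather*}
m(\pi_1,\dots,\pi_k)=\mu(\pi_1)\cdots\mu(\pi_k)\cdot\#(Y/G_0).
\end{gather*}
When this number is finite, it is also $m^\infty(\pi_1,\dots,\pi_k)$.
\end{prop}

\subsection{The general linear group and the Deligne--Simpson problem}

Let $\mathbb K=\R$ or $\C$. An irreducible representation $\pi$ of $\GL(n,\mathbb K)$ is induced from $\boxtimes_a\,\tau_a\otimes|\det|^{i\nu_a}$, where the $\nu_a$ are distinct real numbers and the $\tau_a$ have real infinitesimal character. Let $C(\pi)\subset\mathfrak{gl}(n,\C)$ be the conjugacy class with eigenvalues $\nu_a$ whose Jordan type at $\nu_a$ is that of the generic elements of $\AV(\tau_a)$.

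For $\mathbb K=\R$, a conjugacy class meets the symmetric matrices in a single $\mathrm O(n,\C)$-orbit, and this is compatible with closures \cite{oh}. So $\Lambda(\pi)$ is the set of symmetric matrices in $\overline{C(\pi)}$, and again there is a single multiplicity $\mu(\pi)$. For both fields, $\mu(\pi)=\prod\dim\tau_a$ when the $\tau_a$ are finite-dimensional.

Following Kostov's notion of generic eigenvalues, say that $\pi_1,\dots,\pi_k$ are \emph{in general position} if the following holds. For $0<l<n$, choose $l$ eigenvalues of each $C(\pi_j)$, counted with multiplicities. Then the sum of these $kl$ numbers is never zero.

Let $c_{j,1},\dots,c_{j,w_j}$ be the roots of the minimal polynomial of $A_j\in C(\pi_j)$, with multiplicities. Consider the star-shaped graph with a central vertex $0$ and $k$ legs, the $j$-th leg having the vertices $[j,1],\dots,[j,w_j-1]$. Define a vector $\alpha$ in the root lattice of the corresponding Kac--Moody algebra by
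\begin{gather*}
\alpha_0=n,\qquad \alpha_{[j,l]}=\operatorname{rank}\,(A_j-c_{j,1})\cdots(A_j-c_{j,l}).
\end{gather*}

\begin{theor}\label{gln}
Let $\pi_1,\dots,\pi_k$ be irreducible representations of $\GL(n,\mathbb K)$ in general position, whose central characters have trivial product.
\begin{enumerate}
\item[$(i)$] If $\alpha$ is not a root, there is no non-zero invariant $k$-linear form.
\item[$(ii)$] If $\alpha$ is a real root, then $m(\pi_1,\dots,\pi_k)=m^\infty(\pi_1,\dots,\pi_k)=\mu(\pi_1)\cdots\mu(\pi_k)$.
\item[$(iii)$] If $\alpha$ is an imaginary root, then $m(\pi_1,\dots,\pi_k)=\infty$.
\end{enumerate}
\end{theor}

\begin{proof}
Take $G_\R=\GL(n,\mathbb K)^k/\mathbb K^\times$ and $H_\R=\PGL(n,\mathbb K)$. If a tuple in $Y$ had a non-zero proper invariant subspace, taking traces on it would contradict general position. By Schur's lemma the stabilizers are trivial, and Theorem~\ref{main} applies.

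By \cite[Theorem 1 and Section 6]{cb2}, the equation $A_1+\dots+A_k=0$ has a solution with $A_j\in C(\pi_j)$ if and only if $\alpha$ is a root. The solution is unique up to conjugation if $\alpha$ is real, and there are infinitely many classes of solutions if $\alpha$ is imaginary. In view of Proposition~\ref{dimY}, this proves the theorem for $\mathbb K=\C$.

Let $\mathbb K=\R$. Assertion $(i)$ follows in the same way. The number $\delta-\dim H$ is half of its value for $\mathbb K=\C$. If two irreducible symmetric tuples are conjugate by $g$, then $g^Tg$ is scalar, so they lie in one $K'$-orbit. It only remains to show that $Y\neq\varnothing$ when $\alpha$ is a root.

Orient the graph towards $0$. As in \cite{cb2}, a solution gives a simple representation $(x,y)$ of dimension $\alpha$ of the doubled quiver, satisfying $[x,y]=\kappa$. Here commutators are summed over the arrows, and $\kappa$ is the real scalar $-\sum_jc_{j,1}$ at $0$ and $c_{j,l}-c_{j,l+1}$ at $[j,l]$.

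We claim that $[x,y]=\kappa$ has a real solution. Suppose that $\alpha$ is neither a simple root nor in the fundamental region. Then some simple reflection lowers $\alpha$, and $\kappa$ is non-zero at the corresponding vertex by \cite[Lemma 7.2]{cb1}. The reflection functor at this vertex is defined over $\R$. So we may assume that $\alpha$ is a simple root or lies in the fundamental region. General position implies that $\alpha$ is indivisible, and reflections preserve this property. By Kac's theorem, a general real $x$ then has only scalar endomorphisms. The linear map $y\mapsto[x,y]$ is therefore onto the elements of total trace zero, and the claim follows.

Choose a real solution of minimal norm. It satisfies $[x,x^T]+[y,y^T]=0$. For
\begin{gather*}
z=\tfrac12\big((1+i)x+(1-i)y^T\big)
\end{gather*}
we obtain
\begin{gather*}
[z,z^T]=\tfrac12\big([x,y]+[x,y]^T\big)+\tfrac i2\big([x,x^T]+[y,y^T]\big)=\kappa.
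\end{gather*}
Let $z_j$ be the component of $z$ on the arrow from $[j,1]$ to $0$. The matrices $z_jz_j^T+c_{j,1}$ are symmetric and have sum zero. They lie in $\overline{C(\pi_j)}$ by \cite[Theorem 2.1]{cb3}. So $Y\neq\varnothing$.
\end{proof}

\subsection{An example}

Let $n=2q\geq4$, and let $\pi_1$ be a Speh representation of $\GL(2q,\R)$. Then $C(\pi_1)$ has $q$ Jordan blocks of size $2$, and $\mu(\pi_1)=1$. Let $\pi_2$ be induced from a character of the parabolic subgroup of type $(q,q-1,1)$, and let $\pi_3$ be induced from a character of a Borel subgroup, in both cases with distinct $\nu_a$.

The vector $\alpha$ is that of Simpson's even family \cite{si}, which is a real root. Assume that the three representations are in general position and that their central characters have trivial product. Then, up to a scalar, there is exactly one continuous symmetry breaking operator from $\pi_1\otimes\pi_2$ to $\pi_3^\vee$.

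\subsection{The case $n=2$ and the conformal groups}

The groups $\PGL(2,\R)$ and $\PGL(2,\C)$ act conformally in dimensions $1$ and $2$. Let $\pi_1$, $\pi_2$, $\pi_3$ be infinite-dimensional irreducible representations, and let $\pm\nu_j$ be the eigenvalues of $C(\pi_j)$. Then $\alpha$ is the highest root of $D_4$ and $\mu(\pi_j)=1$. Theorem~\ref{gln} gives existence and uniqueness of the invariant trilinear form whenever
\begin{gather*}
\nu_1\pm\nu_2\pm\nu_3\neq0,
\end{gather*}
in agreement with \cite{lo}. The parameters $(\lambda,\mu,\lambda+\mu+2m)$ of the Rankin--Cohen brackets and of the operators of \cite{ck} lie on the hyperplanes where this condition fails.

\begin{thebibliography}{99}
\small

\bibitem{ag} Aizenbud A., Gourevitch D., Finite multiplicities beyond spherical spaces, arXiv:2109.00204.

\bibitem{aj} Andersen H.H., Jantzen J.C., Cohomology of induced representations for algebraic groups, \textit{Math. Ann.} \textbf{269} (1984).

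\bibitem{bd} van den Ban E., Delorme P., Quelques propri\'et\'es des repr\'esentations sph\'eriques pour les espaces sym\'etriques r\'eductifs, \textit{J.~Funct. Anal.} \textbf{80} (1988).

\bibitem{bb} Beilinson A., Bernstein J., A generalization of Casselman's submodule theorem, \textit{Progr. Math.} \textbf{40}, Birkh\"auser, 1983.

\bibitem{bk} Bernstein J., Kr\"otz B., Smooth Fr\'echet globalizations of Harish-Chandra modules, \textit{Israel J. Math.} \textbf{199} (2014).

\bibitem{bfg} Bezrukavnikov R., Finkelberg M., Ginzburg V., Cherednik algebras and Hilbert schemes in characteristic $p$, \textit{Represent. Theory} \textbf{10} (2006).

\bibitem{bi} Bitoun T., On the $p$-supports of a holonomic $\mathcal D$-module, \textit{Invent. Math.} \textbf{215} (2019).

\bibitem{ck} Clerc J.-L., Koufany K., Symmetry breaking differential operators for tensor products of spinorial representations, \textit{SIGMA} \textbf{17} (2021), 049.

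\bibitem{co} Clerc J.-L., {\O}rsted B., Conformally invariant trilinear forms on the sphere, \textit{Ann. Inst. Fourier} \textbf{61} (2011).

\bibitem{cb1} Crawley-Boevey W., Geometry of the moment map for representations of quivers, \textit{Compositio Math.} \textbf{126} (2001).

\bibitem{cb2} Crawley-Boevey W., On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero, \textit{Duke Math. J.} \textbf{118} (2003).

\bibitem{cb3} Crawley-Boevey W., Indecomposable parabolic bundles and the existence of matrices in prescribed conjugacy class closures with product equal to the identity, \textit{Publ. Math. IH\'ES} \textbf{100} (2004).

\bibitem{fr} Frahm J., Symmetry breaking operators for strongly spherical reductive pairs, \textit{Publ. RIMS} \textbf{59} (2023).

\bibitem{fp} Friedlander E., Parshall B., Modular representation theory of Lie algebras, \textit{Amer. J. Math.} \textbf{110} (1988).

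\bibitem{gs} Gourevitch D., Sayag E., Annihilator varieties of distinguished modules of reductive Lie algebras, arXiv:2001.11746.

\bibitem{hlr} Hausel T., Letellier E., Rodriguez-Villegas F., Arithmetic harmonic analysis on character and quiver varieties, \textit{Duke Math. J.} \textbf{160} (2011).

\bibitem{hs} Hecht H., Schmid W., Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules, \textit{Acta Math.} \textbf{151} (1983).

\bibitem{hsw} Hochs P., Song Y., Wu S., A geometric formula for multiplicities of $K$-types of tempered representations, \textit{Trans. Amer. Math. Soc.} \textbf{372} (2019).

\bibitem{ja} Jantzen J.C., Representations of algebraic groups, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{ka1} Kashiwara M., The Riemann--Hilbert problem for holonomic systems, \textit{Publ. RIMS} \textbf{20} (1984).

\bibitem{ka2} Kashiwara M., Representation theory and $D$-modules on flag varieties, \textit{Ast\'erisque} \textbf{173--174} (1989).

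\bibitem{kk} Kashiwara M., Kawai T., On holonomic systems of microdifferential equations.~III, \textit{Publ. RIMS} \textbf{17} (1981).

\bibitem{ks} Kashiwara M., Schapira P., Sheaves on manifolds, Springer, 1990.

\bibitem{ki1} Kitagawa M., Uniformly bounded multiplicities, polynomial identities and coisotropic actions, arXiv:2109.05555.

\bibitem{ki2} Kitagawa M., Family of $\mathcal D$-modules and representations with a boundedness property, arXiv:2109.05556.

\bibitem{ko} Kobayashi T., A program for branching problems in the representation theory of real reductive groups, \textit{Progr. Math.} \textbf{312}, Birkh\"auser, 2015.

\bibitem{koo} Kobayashi T., Oshima T., Finite multiplicity theorems for induction and restriction, \textit{Adv. Math.} \textbf{248} (2013).

\bibitem{ksp} Kobayashi T., Speh B., Symmetry breaking for representations of rank one orthogonal groups, \textit{Mem. Amer. Math. Soc.} \textbf{238} (2015).

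\bibitem{kon} Kontsevich M., Holonomic $\mathcal D$-modules and positive characteristic, \textit{Jpn. J. Math.} \textbf{4} (2009).

\bibitem{lo} Loke H.Y., Trilinear forms of $\mathfrak{gl}_2$, \textit{Pacific J. Math.} \textbf{197} (2001).

\bibitem{ac} Multiplicity one for Harish-Chandra modules and automatic continuity, preprint, arXiv:2612.49099.

\bibitem{nv} Nelson P.D., Venkatesh A., The orbit method and analysis of automorphic forms, \textit{Acta Math.} \textbf{226} (2021).

\bibitem{oh} Ohta T., The singularities of the closures of nilpotent orbits in certain symmetric pairs, \textit{Tohoku Math. J.} \textbf{38} (1986).

\bibitem{pa} Paradan P.-E., Kirillov's orbit method: the case of discrete series representations, \textit{Duke Math. J.} \textbf{168} (2019).

\bibitem{pe} Petukhov A., Bounded reductive subalgebras of $\mathfrak{sl}_n$, \textit{Transform. Groups} \textbf{16} (2011).

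\bibitem{pr} Premet A., Support varieties of non-restricted modules over Lie algebras of reductive groups, \textit{J.~London Math. Soc.} \textbf{55} (1997).

\bibitem{ps} Premet A., Skryabin S., Representations of restricted Lie algebras and families of associative $\mathcal L$-algebras, \textit{J.~Reine Angew. Math.} \textbf{507} (1999).

\bibitem{se} Seshadri C.S., Geometric reductivity over arbitrary base, \textit{Adv. Math.} \textbf{26} (1977).

\bibitem{si} Simpson C.T., Products of matrices, \textit{CMS Conf. Proc.} \textbf{12}, Amer. Math. Soc., 1991.

\bibitem{sv} Speh B., Vogan D., Reducibility of generalized principal series representations, \textit{Acta Math.} \textbf{145} (1980).

\bibitem{vo1} Vogan D., Associated varieties and unipotent representations, \textit{Progr. Math.} \textbf{101}, Birkh\"auser, 1991.

\bibitem{vo2} Vogan D., A Langlands classification for unitary representations, \textit{Adv. Stud. Pure Math.} \textbf{26} (2000).

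\end{thebibliography}
\end{document}
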